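\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}

\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\ep{\varepsilon}
\def\p{\partial}
\def\la{\langle}
\def\ra{\rangle}
\def\R{\mathbb{R}}
\def\tr{\operatorname{tr}}
\def\Div{\operatorname{div}}
\def\Ric{\operatorname{Ric}}
\def\vol{\mathrm{vol}}
\def\Lie{\mathcal{L}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cM{\mathcal{M}}
\def\cF{\mathcal{F}}
\def\cH{\mathcal{H}}
\def\cW{\mathring{\mathcal{W}}}

\begin{document}

\title{Stability of Kottler black holes in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Using a second order expansion of the scalar curvature against a static potential, we prove that Schwarzschild--de Sitter and Schwarzschild--anti-de Sitter black holes are mode stable in every dimension. The same estimate proves the non-degeneracy conjecture of Chru\'sciel, Delay and Klinger for Riemannian Kottler metrics and determines their Morse index.
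\end{abstract}

\maketitle

\section{Introduction}

In 2003, Kodama and Ishibashi \cite{KI03} reduced the linearized Einstein equations on a static black hole of arbitrary dimension to wave equations in two variables. The black holes in question are the Kottler metrics
\be\label{kottler}
g=-f\,dt^2+\frac{dr^2}{f}+r^2\sigma,\qquad f(r)=K-\frac{2M}{r^{n-1}}+\ep r^2 .
\ee
Here $(N^n,\sigma)$, $n\ge2$, is a closed connected manifold with $\Ric(\sigma)=(n-1)K\sigma$, and $K,\ep\in\{-1,0,1\}$. The metric $g$ has dimension $n+2$ and satisfies $\Ric(g)=-(n+1)\ep g$. Its perturbations split into tensor, vector and scalar types.

\begin{thm}[Ishibashi and Kodama \cite{IK03,KI04}]\label{thm-IK}
Let $N$ be the round sphere. There are no growing modes of tensor or vector type. There are no growing modes of scalar type in each of the following cases:
\begin{itemize}
\item $\ep=0$ and $n\ge 2$
\item $\ep=-1$ and $n\le 4$
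\item $\ep=1$ and $n=2$.
\end{itemize}
\end{thm}

The other cases were left open in \cite{KI04,IK11}, the difficulty being that the scalar potential changes sign. Konoplya and Zhidenko \cite{KZ07,KZ08} found numerical evidence for stability when $n+2\le 11$. Kodama \cite{Kodama} treated static perturbations, and Birmingham and Mokhtari \cite{BiMo} treated hyperbolic horizons with $M\le0$. To our knowledge, the general case has had no proof.

We settle all the remaining cases. The static region $I\times N$ is one of the following:
\begin{itemize}
\item $\ep=1$ and $I=(r_0,\infty)$, where $r_0>0$ and $f(r_0)=0<f'(r_0)$
\item $\ep=-1$, $K=1$, $M>0$ and $I=(r_0,r_1)$, where $r_0<r_1$ are simple positive zeros of $f$.
\end{itemize}
Let $dr_*=dr/f$. The coordinates $t+r_*$ and $t-r_*$ extend $g$ to the future horizons $r=r_0$ and $r=r_1$ respectively. Let $L$ be the linearization of $g\mapsto\Ric(g)+(n+1)\ep g$. A \emph{mode of frequency} $\omega\in\mathbb C$ is a complex symmetric $2$-tensor $h$, smooth up to the future horizons, with $L(h)=0$ and $\Lie_{\p_t}h=-i\omega h$. When $\ep=1$ we also require
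\be\label{decay}
|h|+|\nabla h|=O(r^{-\delta}),\qquad \delta=n+\tfrac34,
\ee
at fixed $t$, in static orthonormal frames. This is slightly weaker than the usual fall-off $r^{-n-1}$ of perturbations which fix the conformal boundary.

\begin{thm}\label{thm-sphere}
Let $g$ be a Schwarzschild--de Sitter or Schwarzschild--anti-de Sitter metric of any dimension $n+2\ge4$. Every mode with $\operatorname{Im}\omega\ge0$ and $\omega\ne0$ is pure gauge, i.e. it equals $\Lie_\xi g$ for a smooth vector field $\xi$.
\end{thm}

The roundness of the horizon is not needed. For an Einstein metric, write $P=\nabla^*\nabla-2\mathring R$ for the Einstein operator on symmetric $2$-tensors, where $(\mathring Rh)_{ij}=R_{ikjl}h^{kl}$. We call $N$ \emph{admissible} if
\begin{itemize}
\item $P_\sigma\ge0$ on transverse traceless tensors
\item when $K=1$, $-\Delta_\sigma$ has no eigenvalue in the open interval $(n,2n-2)$.
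\end{itemize}
Every closed space form is admissible (see Section \ref{sec-estimate}). For $K=1$, admissibility amounts to linear stability for Perelman's entropy \cite{CHI}.

\begin{thm}\label{thm-mode}
The conclusion of Theorem \ref{thm-sphere} holds for every Kottler metric as above with $N$ admissible.
\end{thm}

Our method also applies in Riemannian signature. Let $\ep=1$, replace $-f\,dt^2$ by $f\,dt^2$, and give $t$ the period $4\pi/f'(r_0)$. This produces a complete Einstein metric on $X=\R^2\times N$. It is called \emph{non-degenerate} if $P$ has no $L^2$ kernel. Non-degeneracy is the hypothesis under which one can deform the conformal infinity and construct families of stationary black holes \cite{ACD,CDK}. Put
$$r_c=\sqrt{\frac{n-1}{n+1}} .$$

\begin{thm}[Chru\'sciel, Delay and Klinger \cite{CDK}]\label{thm-CDK}
If $n=2$, the Riemannian Kottler metric is non-degenerate except when $K=1$ and $r_0=r_c$.
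\end{thm}

They conjectured that the same is true for all $n$, with $N$ a closed space form. For $n>2$, it was known for certain ranges of $M$ \cite{ACD,CDK,Klinger}. We prove the conjecture and count the negative eigenvalues as well.

\begin{thm}\label{thm-index}
Let $(X,g)$ be a Riemannian Kottler metric with $n\ge2$ and $N$ admissible.
\begin{enumerate}
\item[(i)] If $K\le0$, or if $K=1$ and $r_0>r_c$, then $P$ is positive definite.
\item[(ii)] If $K=1$ and $r_0=r_c$, then $P\ge0$ and its $L^2$ kernel has dimension one.
\item[(iii)] If $K=1$ and $r_0<r_c$, then $P$ has no $L^2$ kernel and has exactly one negative eigenvalue, counted with multiplicity.
\end{enumerate}
\end{thm}

Theorem \ref{thm-index} may be compared with the work of Prestidge \cite{Prestidge}, who observed the change of sign at $r_c$ numerically, among spherically symmetric perturbations in dimension four.

Our approach comes from the perturbation analysis of Brendle and Marques \cite{BM} and of Miao and Tam \cite{MT}, in which the scalar curvature is integrated against a potential and expanded to second order. In \cite{MT}, the resulting quadratic form contains a zeroth order term of the wrong sign, and this term is absorbed with the help of a constraint and an eigenvalue bound. We carry out the expansion on the slice
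$$\bar\gamma=f^{-1}dr^2+r^2\sigma,$$
whose static potential is $\lambda=\sqrt f$, for the functional
$$\cF(\gamma)=\int_{I\times N}[R(\gamma)-R(\bar\gamma)]\,\lambda\ d\vol_\gamma .$$
Once the linearized constraint is solved, the second order term is a one-dimensional form $Q$ with a very simple potential. Its negative part can be absorbed whenever the relevant eigenvalue of $N$ is at least $2(n-1)K$. This gives the following result, and the estimate behind it drives all the theorems above.

\begin{thm}\label{thm-second}
Let $Y$ satisfy $-\Delta_\sigma Y=\mu Y$ and $\int_NY^2=1$, where $\mu>\max(0,nK)$ and $\mu\ge2(n-1)K$. Given $b,\phi\in C_c^\infty(I)$, not both zero, let
\be\label{family}
\gamma_s=e^{2sbY}f^{-1}dr^2+e^{2s\phi Y}r^2\sigma .
\ee
If $\frac{d}{ds}R(\gamma_s)=0$ at $s=0$, then $\cF(\gamma_s)<0$ for small $s\ne0$.
\end{thm}

Several other ideas are borrowed. The use of the second variation of the Hamiltonian to find a master variable is due to Moncrief \cite{Moncrief}, and its relation to stability was developed by Hollands and Wald \cite{HW}. Our two-dimensional covariant calculation is modeled on \cite{GS,ST}. Completing a square with a multiplier is the $S$-deformation method of \cite{IK03}. The new ingredient is the multiplier \eqref{theta}, which works for all $n$, $\ep$ and $M$ at once. We make no claim about decay rates, nonlinear stability or charged black holes.

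In Section \ref{sec-formula}, we compute the second variation of $\cF$ and the linearized Einstein equations. Section \ref{sec-estimate} contains the main estimate and the proof of Theorem \ref{thm-second}. We prove Theorem \ref{thm-mode}, hence Theorem \ref{thm-sphere}, in Section \ref{sec-mode}, and Theorem \ref{thm-index} in Section \ref{sec-index}. Section \ref{sec-other} compares $Q$ with the potential in \cite{KI03} and shows that the eigenvalue bound is sharp.

\section{Formulas for a perturbed Kottler metric}\label{sec-formula}

Let $Y$ be a function on $N$ with $-\Delta_\sigma Y=\mu Y$ and $\int_NY^2=1$. Put $m=\mu-nK$. A superscript $\circ$ denotes the trace-free part. Bochner's formula gives
$$\int_N|(\nabla^2Y)^\circ|^2=\frac{n-1}{n}\,\mu m,$$
so $m\ge0$ if $\mu>0$. We call $Y$ \emph{generic} if $\mu>0$ and $m>0$. For $\mu>0$, define
\be\label{HU}
\begin{gathered}
H=m+\frac{n(n+1)M}{r^{n-1}},\qquad U=\frac{2(n-1)m}{H}-(n-2),\\
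a=\frac{r^{2-n}}{H^2},\qquad q=\frac{\mu Ua}{nr^2},
\end{gathered}
\ee
and
$$Q(\psi)=\int_I\left(af|\psi'|^2+q|\psi|^2\right)dr .$$
We will often use the identities
\be\label{ids}
\begin{gathered}
H=\mu+\tfrac n2(rf'-2f),\qquad rH'=-(n-1)(H-m),\qquad \frac{ra'}{a}=2-U,\\
G:=rf'+(n-1)f=(n-1)K+(n+1)\ep r^2 .
\end{gathered}
\ee
The function $H$ is positive on $\bar I$. This is clear if $M>0$. If $M\le0$, then $H$ is nondecreasing and $H(r_0)=\mu+\frac n2r_0f'(r_0)>0$.

\begin{thm}\label{thm-formula}
Suppose $\mu>0$. For the family \eqref{family}, let
$$\chi=r\phi'-b,\qquad \Psi=r^{n-1}(H\phi-nf\chi).$$
Then $\frac d{ds}R(\gamma_s)=0$ at $s=0$ if and only if
\be\label{constraint}
\Psi'=\mu r^{n-2}\chi .
\ee
In this case,
\be\label{main-formula}
\cF(\gamma_s)=-\frac{n(n-1)m}{\mu}\,Q(\Psi)\,s^2+O(s^3).
\ee
\end{thm}

\begin{proof}
Write $\gamma_s=u^2dr^2+\rho^2\sigma$. The level sets $\Sigma$ of $r$ are umbilic, with mean curvature
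$$\cH=\frac{n\rho'}{u\rho}=\frac{n\lambda}{r}(1+s\chi Y)+O(s^2).$$
The Gauss equation and the second variation of area give
\be\label{gauss}
R(\gamma_s)=R_\Sigma-\frac{2\Delta_\Sigma u}{u}-\frac{2\cH'}{u}-\frac{n+1}{n}\cH^2 ,
\ee
where
$$R_\Sigma=\rho^{-2}\left[n(n-1)K+2(n-1)s\mu\phi Y-(n-1)(n-2)s^2\phi^2|\nabla Y|^2\right].$$
Linearizing and using \eqref{ids}, we find
\begin{align*}
\frac{r^2}{2}\frac{d}{ds}\Big|_{s=0}R(\gamma_s)
&=Y\left[(n-1)m\phi+Hb-nrf\chi'-n\left(\tfrac12rf'+nf\right)\chi\right]\\
&=Y\left(r^{2-n}\Psi'-\mu\chi\right).
\end{align*}
This proves the first assertion.

Next, $R(\bar\gamma)=-n(n+1)\ep$, and $\cF(\gamma_s)=O(s^2)$ because $\lambda$ is a static potential. Multiply \eqref{gauss} by $\lambda u\rho^n$ and integrate over $J\times N$, where $J\subset I$ is a compact interval whose interior contains the supports of $b$ and $\phi$. The term with $\Delta_\Sigma u$ drops out. After integrating the term with $\cH'$ by parts, $\cF(\gamma_s)$ equals, up to a constant, the integral of
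$$e^{sbY}\left[R_\Sigma+n(n+1)\ep\right]\rho^n+e^{-sbY}\left[nf'\rho'\rho^{n-1}+n(n-1)f(\rho')^2\rho^{n-2}\right].$$
The coefficient of $s^2$ is therefore $\cF_2=\int r^{n-2}\ell\,dr$, where
\begin{align*}
\ell={}&2(n-1)m\phi b+\left[(n-1)(n-2)\mu-2n(n-1)^2K+n^3G\right]\phi^2+nGb^2\\
&+n\left[G+(n-1)f\right](n\phi-b)\,r\phi'+n(n-1)f(r\phi')^2 .
\end{align*}
Substitute $b=r\phi'-\chi$ and integrate the terms containing $\phi\phi'$ by parts, using
$$\left(r^{n-1}[G+(n-1)f]\right)'=r^{n-2}\left[2nG-2(n-1)K\right].$$
The result is
$$\cF_2=-\int r^{n-2}\left[(n-1)m(\phi^2+2\phi\chi)-nG\chi^2+nr^2f'\chi\phi'\right]dr .$$
The constraint \eqref{constraint} can be written as
$$Hr\phi'=(\mu+nG)\chi-(n-1)m\phi+nrf\chi'.$$
We use it to eliminate $\phi'$, and then integrate $\chi\chi'$ by parts. By \eqref{ids},
$$\frac{n^2}{2}\,r^{2-n}\left(\frac{r^nff'}{H}\right)'=\frac{nrf'(\mu+nG)}{H}-nG-\frac{n(n-1)mf(nf-\mu)}{H^2}.$$
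Hence
$$\cF_2=-(n-1)m\int r^{n-2}\left[\phi^2+\frac{2(\mu-nf)}{H}\phi\chi+\frac{nf(nf-\mu)}{H^2}\chi^2\right]dr .$$
Finally, insert $\phi=(r^{1-n}\Psi+nf\chi)/H$ and $\chi=r^{2-n}\Psi'/\mu$. This gives
$$\cF_2=-(n-1)m\int a\left[\frac{\Psi^2}{r^2}+\frac{2\Psi\Psi'}{r}+\frac n\mu f(\Psi')^2\right]dr .$$
Since $(a/r)'=(1-U)a/r^2$, one more integration by parts yields \eqref{main-formula}.
\end{proof}

We now show that the form $Q$ also governs the linearized Einstein equations, in either signature. Write $g=g_B+r^2\sigma$, where $B$ is the $(t,r)$ surface. It includes the future horizons in the Lorentzian case and the origin of $\R^2$ in the Riemannian case. In the rest of this section, $D$, $\Div$, $\Delta$, $\tr$ and $\la\cdot,\cdot\ra$ refer to $g_B$. Note that
$$\la Dr,Dr\ra=f,\qquad D^2r=\tfrac12f'g_B.$$
For an arbitrary metric and positive function $\rho$ on $B$, put
\begin{gather*}
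\cA=(n-1)(K-\la D\rho,D\rho\ra)+(n+1)\ep\rho^2-\rho\Delta\rho,\qquad \cB=(D^2\rho)^\circ,\\
\cM=\rho^{n-1}\left(K-\la D\rho,D\rho\ra+\ep\rho^2\right).
\end{gather*}
Differentiation gives
\be\label{dM}
D\cM=\rho^{n-2}\cA\,D\rho-2\rho^{n-1}\cB(D\rho).
\ee
At $(g_B,r)$ we have $\cA=0$, $\cB=0$ and $\cM=2M$.

Consider a perturbation
\be\label{RW}
h=YF+2Y\phi\,r^2\sigma,
\ee
where $F$ is a symmetric $2$-tensor and $\phi$ is a function on $B$. A dot denotes the derivative at $s=0$ along $(g_B+sF,\,re^{s\phi})$. Then
\be\label{Mdot}
\dot\cM=r^{n-1}\left[(rf'-2f)\phi+F(Dr,Dr)-2r\la Dr,D\phi\ra\right].
\ee
Writing $\cA=(n-1)K+(n+1)\ep\rho^2-\frac1n\rho^{2-n}\Delta\rho^n$, we also obtain
\be\label{Adot}
\begin{split}
\dot\cA={}&-r^2\Delta\phi-2nr\la Dr,D\phi\ra-2(n-1)K\phi\\
&+r^{2-n}\Div\left(r^{n-1}F(Dr)\right)-\tfrac r2\la Dr,D\tr F\ra .
\end{split}
\ee
Let $E=\frac12\tr F+(n-2)\phi$. The usual formulas for the Ricci tensor (compare \cite{KI03,KI04}) give the following components of $L(h)$, with Latin indices on $B$ and Greek indices on $N$:
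\begin{align*}
L(h)^\circ_{ij}&=Y\left(-\frac nr\dot\cB+\frac{\mu}{2r^2}F^\circ\right)_{ij},\\
L(h)_{\alpha\beta}&=Y(\dot\cA+\mu\phi)\sigma_{\alpha\beta}-E\,\nabla_\alpha\nabla_\beta Y,\\
2L(h)_{i\alpha}&=\left[r^{2-n}D^j(r^{n-2}F_{ij})-rD_i\left(r^{-1}\tr F\right)-2(n-1)D_i\phi\right]\p_\alpha Y .
\end{align*}
Thus $L(h)=0$ implies
\begin{gather}
\dot\cB=\frac{\mu}{2nr}F^\circ,\qquad \dot\cA=-\mu\phi-\frac\mu nE, \label{E1}\\
\Div(r^{n-2}F)=2D(r^{n-2}\phi)+2r^{n-1}D(E/r)\quad\text{if }\mu>0, \label{E2}\\
E=0\quad\text{if $Y$ is generic.} \label{E3}
\end{gather}

\begin{prop}\label{prop-master}
Let $h$ in \eqref{RW} solve $L(h)=0$, and define
$$\Psi=\tfrac n2\dot\cM+\mu r^{n-1}\phi .$$
\begin{enumerate}
\item[(i)] If $\mu=0$, then $\dot\cM$ is constant.
\item[(ii)] If $\mu>0$, then
\be\label{recover}
r^{n-1}H\phi=\Psi+\frac n\mu\,r\la Dr,D\Psi\ra ,
\ee
and $\Psi=0$ implies $h=0$.
\item[(iii)] If $Y$ is generic, then $\Div(aD\Psi)=q\Psi$.
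\end{enumerate}
\end{prop}

\begin{proof}
Let $W=\frac12r^{n-2}F(Dr)-r^{n-1}D\phi$. Linearize \eqref{dM} and apply \eqref{E1}. Since $F^\circ=F-[E-(n-2)\phi]g_B$, the terms with $E$ cancel, and
$$D\dot\cM=-\frac\mu n r^{n-2}\left[F(Dr)+2(n-1)\phi\,Dr\right]=-\frac{2\mu}{n}\left[W+D(r^{n-1}\phi)\right].$$
This proves (i) and shows that $D\Psi=-\mu W$. If $\mu>0$, then \eqref{Mdot} and \eqref{ids} give $\Psi=r^{n-1}H\phi+nr\la W,Dr\ra$, which is \eqref{recover}. In particular, $\Psi$ is the variable of Theorem \ref{thm-formula}.

Suppose $\mu>0$ and $\Psi=0$. Then $W=0$, $\phi=0$ and $F(Dr)=0$. As $Dr$ is not null where $f>0$, it remains to show that $\tr F=2E$ vanishes. For generic $Y$, this is \eqref{E3}. Otherwise $K=1$, $\mu=n$ and $M>0$. In this case \eqref{Adot} and \eqref{E1} give $r\la Dr,DE\ra=E$. Pairing \eqref{E2} with $Dr$ gives
$$-rf'E=2r\la Dr,DE\ra-2fE=2(1-f)E .$$
Since $rf'+2-2f=2(n+1)Mr^{1-n}\ne0$, we get $E=0$. This proves (ii).

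For (iii), we have $\tr F=-2(n-2)\phi$. By \eqref{Adot} and \eqref{E1},
$$r^2\Delta\phi+(n-2)r\la Dr,D\phi\ra+[\mu-2(n-1)K]\phi+2r^{2-n}\Div(rW)=0 .$$
By \eqref{E2} and the definition of $W$,
$$r^{3-n}\Div W=-r^2\Delta\phi-(n-2)r\la Dr,D\phi\ra+(n-2)\left(f-\tfrac12rf'\right)\phi .$$
Eliminate $\Delta\phi$ between these two equations and use \eqref{ids}. We obtain
$$r\Div W+2\la W,Dr\ra+\tfrac1n\,Ur^{n-2}H\phi=0 .$$
With $W=-D\Psi/\mu$ and \eqref{recover}, this becomes
$$\Delta\Psi+\frac{2-U}{r}\la Dr,D\Psi\ra=\frac{\mu U}{nr^2}\Psi,$$
which is (iii) because $ra'/a=2-U$.
\end{proof}

\section{An estimate for the quadratic form}\label{sec-estimate}

When $n>2$, the function $U$ can be negative, for example near the horizon of a large black hole. The next lemma shows that the gradient term in $Q$ always compensates for this.

\begin{lma}\label{lma-key}
Suppose $Y$ is generic and $\nu:=n[\mu-2(n-1)K]\ge0$. Define
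\be\label{theta}
x=n(n-2)f,\qquad \theta=\frac{x}{x+2H},\qquad w=\frac{\mu a\theta}{nr}.
\ee
Then, for any $C^1$ function $\psi$ on $I$,
\be\label{square}
af|\psi'|^2+q|\psi|^2+\left(w|\psi|^2\right)'=af\left|\psi'+\frac{w\psi}{af}\right|^2+\frac{\mu a}{nr^2}\,Z|\psi|^2,
\ee
where
\be\label{Z}
Z=\frac{x^2+(8H+\nu)x+4H\nu}{(x+2H)^2}>0\quad\text{on }I .
\ee
\end{lma}

\begin{proof}
Expanding the square and using $ra'/a=2-U$, we see that \eqref{square} holds with
$$Z=\theta+(1-\theta)U+r\theta'-\frac{\mu\theta^2}{nf}.$$
Therefore
$$(x+2H)^2Z=x(x+2H)+2HU(x+2H)+2Hrx'-2xrH'-(n-2)\mu x .$$
By \eqref{HU} and \eqref{ids},
\begin{gather*}
HU=2(n-1)m-(n-2)H,\qquad rx'=2x+2(n-2)(H-\mu),\\
rH'=-(n-1)(H-m).
\end{gather*}
On substituting, the terms in $H^2$ cancel. Since $2(n-1)m-(n-2)\mu=\nu$, what remains is the numerator in \eqref{Z}. If $n>2$, then $x>0$ on $I$. If $n=2$, then $x=0$ and $\nu=2m>0$. In both cases $Z>0$.
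\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-second}]
Under \eqref{constraint}, $\Psi$ determines $\chi$, $\phi$ and $b$. Hence $\Psi\not\equiv0$, and Lemma \ref{lma-key} gives $Q(\Psi)>0$. Now apply \eqref{main-formula}.
\end{proof}

If $N$ is admissible, then $\nu\ge0$ for every generic $Y$. To see that space forms are admissible, recall an inequality of Koiso \cite{Koiso}. On a $k$-manifold with $\Ric=-(k-1)g$ and Weyl tensor $\mathcal W$, every compactly supported trace-free $h$ satisfies
\be\label{koiso}
\int\la Ph,h\ra\ge\int\left[(k-2)|h|^2-\la\cW h,h\ra\right].
\ee
This covers $K=-1$. For $K\ge0$, we have $P_\sigma=\nabla^*\nabla+2K$ on trace-free tensors. The nonzero Laplace eigenvalues of a spherical space form are either $n$ or at least $2(n+1)$.

From now on, $N$ is admissible. Expanding in eigentensors of $N$, any symmetric $2$-tensor on $B\times N$ splits into components of three types. Below, $u,\phi,\zeta$ are functions on $B$, and $A,\eta$ are $1$-forms on $B$.

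\emph{Tensor type.} Here $h=ur^2T$, where $T$ is transverse traceless on $N$ and $P_\sigma T=\kappa T$, $\kappa\ge0$.

\emph{Vector type.} Here
$$h=r^2(A\otimes V+V\otimes A)+ur^2\Lie_V\sigma,$$
where $V$ is a co-closed $1$-form on $N$, identified with a vector field by $\sigma$, and $[\nabla^*\nabla-(n-1)K]V=\kappa V$. Since $2\kappa\int|V|^2=\int|\Lie_V\sigma|^2$, we have $\kappa\ge0$. We take $u=0$ if $\kappa=0$.

\emph{Scalar type.} Here
$$h=YF+\eta\otimes dY+dY\otimes\eta+2r^2(\phi Y\sigma+\zeta\nabla^2Y).$$
We take $\zeta=0$ if $Y$ is not generic, and $\eta=0$ if $\mu=0$.

Because $\sigma$ is Einstein, the operator $L$, the divergence and the trace respect this splitting. For the first two types, $L(h)=0$ implies respectively (see \cite{GH,KI04})
\be\label{TV}
\Div(r^nDu)=\kappa r^{n-2}u,\qquad\quad \iota_{D\Omega}\vol_B=\kappa r^n(A-du),
\ee
where $\Omega$ is defined by $dA=r^{-n-2}\Omega\,\vol_B$. For the third type, if $\xi=Y\xi_B+\zeta\nabla^\sigma Y$ with $\xi_B$ a vector field on $B$, then $\Lie_\xi g$ has coefficients
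\be\label{gauge}
F=\Lie_{\xi_B}g_B,\qquad \eta=\xi_B+r^2D\zeta,\qquad \phi=\frac{\xi_B(r)}{r},\qquad \zeta .
\ee

We call a component \emph{exceptional} if it is of vector type with $\kappa=0$, or of scalar type with $Y$ not generic. Only finitely many components are exceptional.

\begin{prop}\label{prop-all}
Let $h$ be a non-exceptional component of a solution of $L(h)=0$. There is a smooth function $\Psi$ on $B$, obtained from $h$ by a linear operation commuting with $\p_t$, and there are smooth functions $a>0$, $q$, $w$ of $r\in\bar I$, with $w=0$ at the horizons, such that
\begin{enumerate}
\item[(i)] $\Div(aD\Psi)=q\Psi$
\item[(ii)] $af|\psi'|^2+q|\psi|^2+(w|\psi|^2)'\ge0$ for every $\psi(r)$, with equality on all of $I$ only if $\psi=0$, or if $h$ is of tensor type and $\psi$ is constant
\item[(iii)] if $\Psi=0$, then $h=\Lie_\xi g$ for a smooth vector field $\xi$
\item[(iv)] if $\ep=1$ and \eqref{decay} holds, then $af\bar\Psi\,\p_r\Psi\to0$ and $w|\Psi|^2\to0$ as $r\to\infty$, and $|\xi|=O(r^{2-\delta})$ in (iii).
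\end{enumerate}
\end{prop}

\begin{proof}
For the tensor type, take $\Psi=u$, $a=r^n$, $q=\kappa r^{n-2}$, $w=0$ and $\xi=0$. The flux in (iv) is $O(r^{n+1-2\delta})$.

For the vector type, take $\Psi=\Omega$, $a=r^{-n}$, $q=\kappa r^{-n-2}$, $w=0$ and $\xi=uV$. Dividing the second equation in \eqref{TV} by $r^n$ and applying $d$ gives (i). If $\Omega=0$, then $A=du$, so $h=\Lie_\xi g$. Under \eqref{decay}, $A$ and $DA$ are $O(r^{-1-\delta})$, while $u$ and $Du$ are $O(r^{-\delta})$. Hence $\Omega=O(r^{n+1-\delta})$ and $D\Omega=O(r^{n-\delta})$, and the flux is $O(r^{n+2-2\delta})$.

For the scalar type, let $\xi=Y\xi_B+\zeta\nabla^\sigma Y$ with $\xi_B=\eta-r^2D\zeta$. By \eqref{gauge}, $h-\Lie_\xi g$ has the form \eqref{RW}, with coefficients
$$\hat F=F-\Lie_{\xi_B}g_B,\qquad \hat\phi=\phi-\xi_B(r)/r.$$
Let $\Psi$ be its function from Proposition \ref{prop-master}, and let $a,q,w$ be given by \eqref{HU} and \eqref{theta}. Then (i)--(iii) follow from Proposition \ref{prop-master} and Lemma \ref{lma-key}.

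Under \eqref{decay}, both $|\xi|$ and $\hat\phi$ are $O(r^{2-\delta})$. Since $\cM$ is constant on the background, $\dot\cM$ is the same for $(\hat F,\hat\phi)$ as for $(F,\phi)$. So \eqref{Mdot} gives $\dot\cM=O(r^{n+1-\delta})$. It follows that $\Psi=O(r^{1/4})$, and then $f\p_r\Psi=O(r^{-3/4})$ by \eqref{recover}. As $H\to m>0$, we have $a=O(r^{2-n})$ and $w=O(r^{1-n})$. Both quantities in (iv) are therefore $O(r^{3/2-n})$.
\end{proof}

\begin{lma}\label{lma-one}
Suppose $\mu>0$ and $m=0$. Then every solution of $L(h)=0$ of scalar type equals $\Lie_\xi g$, where $\xi=Y\xi_B+\zeta\nabla^\sigma Y$ is smooth.
\end{lma}

\begin{proof}
Here $\mu=n$, $M>0$ and $\nabla^2Y=-Y\sigma$. Subtracting $\Lie_{Y\eta}g$ puts $h$ in the form \eqref{RW}. For any function $\zeta$ on $B$, the choice $\xi_B=-r^2D\zeta$ gives a tensor $\Lie_\xi g$ of the same form, with $\phi=-r\la Dr,D\zeta\ra-\zeta$. Its $\dot\cM$ equals that of the pair $(0,-\zeta)$. By \eqref{Mdot}, its function $\Psi$ is
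$$-r^{n-1}H\zeta=-n(n+1)M\zeta .$$
We can thus choose $\zeta$ to cancel the function $\Psi$ of $h$. Proposition \ref{prop-master}(ii) completes the proof.
\end{proof}

\section{Mode stability}\label{sec-mode}

We restate Theorem \ref{thm-mode} and prove it.

\begin{thm}
Let $g$ be a Lorentzian Kottler metric with $\ep=\pm1$ and $N$ admissible. If $h$ is a mode with $\operatorname{Im}\omega\ge0$ and $\omega\neq0$, then $h=\Lie_\xi g$ for a smooth vector field $\xi$.
\end{thm}

\begin{proof}
First let $h$ be a non-exceptional component. Write the function in Proposition \ref{prop-all} as $\Psi=e^{-i\omega t}\psi(r)$. Then
\be\label{ode}
(af\psi')'+\omega^2\frac af\psi=q\psi .
\ee
Smoothness at the future horizons means that $\psi=e^{-i\omega r_*}\psi_0$ near $r_0$ and $\psi=e^{i\omega r_*}\psi_1$ near $r_1$, with $\psi_0$ and $\psi_1$ smooth.

Suppose $\operatorname{Im}\omega>0$. On any interval $[r_-,r_+]\subset I$, \eqref{ode} gives
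$$\int\left[af|\psi'|^2+q|\psi|^2+(w|\psi|^2)'\right]-\omega^2\int\frac af|\psi|^2=\left[af\psi'\bar\psi+w|\psi|^2\right]_{r_-}^{r_+}.$$
The right side tends to $0$ as the interval exhausts $I$. At a horizon this holds because $\psi$ and $f\psi'$ tend to $0$, and at infinity it holds by (iv). Both integrals are nonnegative, and $\omega^2\notin[0,\infty)$. Hence $\psi=0$.

Suppose $\omega$ is real. Then $\operatorname{Im}(af\psi'\bar\psi)$ is constant. Its limit at $r_0$ is $-\omega a|\psi_0|^2$. Its limit at the other end is $\omega a|\psi_1|^2$ if $\ep=-1$, and $0$ if $\ep=1$. So $\psi_0(r_0)=0$, and $\psi=O(r-r_0)$. The indicial roots of \eqref{ode} at $r_0$ are $\pm i\omega/f'(r_0)$, so again $\psi=0$.

By (iii), every non-exceptional component is pure gauge. The gauge fields are built from $u$, $\eta$ and $\zeta$. These are the coefficients of the potentials of the longitudinal parts of $h$, which solve elliptic equations on $N$ with smooth data. The gauge fields therefore sum to a smooth vector field.

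It remains to treat the exceptional components. For the vector type with $\kappa=0$, \eqref{TV} shows that $\Omega$ is constant, hence zero because $\omega\ne0$. Then $dA=0$, and Cartan's formula gives $A=dv$ with $v=iA(\p_t)/\omega$. Thus $h=\Lie_{vV}g$. The scalar type with $\mu>0$ and $m=0$ is covered by Lemma \ref{lma-one}.

Finally, let $\mu=0$. For any metric and function $\rho$ on $B$, define a vector field $\tau$ by $\iota_\tau\vol_B=d\rho$. Then $\tau(\rho)=0$, and the Lie derivative of the metric of $B$ along $\tau$ is a linear function of $\cB$. On the background $\tau=\p_t$, and $\dot\cB=0$ by \eqref{E1}. Linearizing, with the constant $Y$ absorbed into $F$ and $\phi$, we obtain
$$\Lie_{\p_t}h+\Lie_{\dot\tau}g=0 .$$
Hence $h=\Lie_\xi g$ with $\xi=\dot\tau/(i\omega)$.
\end{proof}

\section{Non-degeneracy and the Morse index}\label{sec-index}

In this section $\ep=1$, $B=\R^2$, and $g$ is the Riemannian Kottler metric on $X$. We begin with the kernel of $P$.

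\begin{thm}\label{thm-kernel}
The $L^2$ kernel of $P$ is trivial unless $K=1$ and $r_0=r_c$. In that case its dimension is at most one.
\end{thm}

\begin{proof}
Let $h\in L^2$ satisfy $Ph=0$. On $X$ we have
$$\tr(Ph)=[\nabla^*\nabla+2(n+1)]\tr h,\qquad \Div(Ph)=[\nabla^*\nabla+n+1]\Div h .$$
So $h$ is transverse traceless, and $L(h)=\frac12Ph=0$. By Lee's theorem \cite[Theorem C and Proposition D]{Lee}, $h$ and its covariant derivatives are $O(r^{-\delta'})$ for every $\delta'<n+1$. In particular \eqref{decay} holds. The same is true of each component of $h$, so we may assume $h$ is a single component.

Suppose $h=\Lie_\xi g$ with $|\xi|=O(r^{2-\delta})$. Since $h$ is divergence free, integration by parts gives
$$\int_{\{r\le R\}}|h|^2=O(R^{\,n+3-2\delta})\to0,$$
so $h=0$. In the first three cases below, we produce such a $\xi$.

\emph{Case 1: $h$ is not exceptional.} Multiply the equation in Proposition \ref{prop-all}(i) by $\Psi$ and integrate over $\{r\le R\}\subset B$. By (iv),
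$$\iint_{r\le R}\left[af(\p_r\Psi)^2+q\Psi^2+\p_r(w\Psi^2)+\frac af(\p_t\Psi)^2\right]dr\,dt\to0 .$$
By (ii), $\Psi=0$; for the tensor type we also use $u\to0$ at infinity. Now (iii) and (iv) supply $\xi$.

\emph{Case 2: vector type with $\kappa=0$.} Here $\Omega$ is constant. By Stokes' theorem,
$$\Omega\int_Br^{-n-2}\vol_B=\lim_{R\to\infty}\oint_{r=R}A=0 .$$
Thus $A=dv$ for a function $v$ on $\R^2$. As $|A|=O(r^{-1-\delta})$, we may normalize $v$ so that $v=O(r^{-\delta})$. Take $\xi=vV$.

\emph{Case 3: scalar type with $\mu>0$ and $m=0$.} Let $\xi=Y\xi_B+\zeta\nabla^\sigma Y$ be as in Lemma \ref{lma-one}. The coefficients of $h$ are
$$F=\Lie_{\xi_B}g_B,\qquad \eta=\xi_B+r^2D\zeta,\qquad \phi=\xi_B(r)/r-\zeta.$$
By \eqref{decay}, $F$ and $\phi$ are $O(r^{-\delta})$, while $\eta$ and $D\eta$ are $O(r^{1-\delta})$. Eliminating $\xi_B$ from $\phi$ and from $F(\p_t,\p_t)$, we get
$$rf\p_r\zeta+\zeta=O(r^{1-\delta}),\qquad \p_t^2\zeta+\tfrac12ff'\p_r\zeta=O(r^{1-\delta}).$$
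Hence
$$\p_t^2\zeta-\frac{f'}{2r}\zeta=O(r^{1-\delta}).$$
Now $f'/(2r)\to1$, and $\zeta$ is periodic in $t$. The maximum principle on each circle gives $\zeta=O(r^{1-\delta})$. It follows that $\p_t\zeta=O(r^{1-\delta})$ and $\p_r\zeta=O(r^{-2-\delta})$. Therefore $|\xi|=O(r^{2-\delta})$.

\emph{Case 4: scalar type with $\mu=0$.} That $h$ is transverse traceless means
\be\label{TT}
\tr F=-2n\phi,\qquad \Div(r^nF)=2nr^{n-1}\phi\,Dr .
\ee
Inserting \eqref{TT} in \eqref{Adot}, the equation $\dot\cA=0$ becomes
$$r^2\Delta\phi+nr\la Dr,D\phi\ra+\left[2(n-1)K+n(rf'-2f)\right]\phi+F(Dr,Dr)=0 .$$
By Proposition \ref{prop-master}(i), we can write $\dot\cM=2(n+1)c$ for a constant $c$. Using \eqref{Mdot} to eliminate $F(Dr,Dr)$, we find
\be\label{phi-eq}
r^{-n}\Div(r^{n+2}D\phi)+2(n^2-1)Mr^{1-n}\phi=-2(n+1)c\,r^{1-n}.
\ee
Since $\Delta r=f'$, the function $cr^{-n-1}$ solves \eqref{phi-eq}. Consequently $v=r^{n+1}\phi-c$ satisfies
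$$\Div(r^{-n}Dv)=2(n+1)r^{-n}v,\qquad |v|+|Dv|=O(r^{1/4}).$$
Multiplying by $v$ and integrating gives $v=0$, so $\phi=cr^{-n-1}$.

At the origin of $B$ we have $Dr=0$, and \eqref{Mdot} reads $2(n+1)c=cf'(r_0)/r_0$. Since $r_0f'(r_0)=(n-1)K+(n+1)r_0^2$, this is
$$c\left[(n-1)K-(n+1)r_0^2\right]=0 .$$
So $c=0$ unless $K=1$ and $r_0=r_c$.

To finish, we show that $c=0$ implies $h=0$. If $c=0$, then $\phi=0$. By \eqref{TT}, $r^nF$ is trace free and divergence free, and by \eqref{Mdot}, $F(Dr,Dr)=0$. Let $z$ be a conformal coordinate on $B$ in which $\p_t$ generates rotations about $z=0$. Then $r^nF=\operatorname{Re}(\Phi(z)\,dz^2)$ with $\Phi$ holomorphic, and $\operatorname{Re}(z^2\Phi)=0$. Thus $z^2\Phi$ is constant, and it vanishes at $z=0$. Hence $F=0$.
\end{proof}

The operator $P$ preserves the splitting into pure trace and trace-free tensors, and it is at least $2(n+1)$ on the former. On the latter,
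$$P=\nabla^*\nabla-2-2\cW .$$
Put $\alpha=2Mr^{-n-1}$. The sectional curvature of $g$ is $-f''/2$ on $TB$ and $-f'/(2r)$ on mixed planes. On planes tangent to $N$ it is $(K-f)/r^2$, plus a term $O(r^{-2})$ if $\sigma$ has nonzero Weyl tensor. It follows that $2\cW$ acts on
$$\Pi=g_B-\tfrac2nr^2\sigma$$
by the factor $(n-1)(n+2)\alpha$. Its other eigenvalues on trace-free tensors are $-n(n-1)\alpha$, $(n-1)\alpha$ and $-2\alpha+O(r^{-2})$.

\begin{lma}\label{lma-ends}
\begin{enumerate}
\item[(i)] If $r_0$ is sufficiently large, then $P$ is positive definite.
\item[(ii)] If $K=1$ and $r_0$ is sufficiently small, then $P$ takes a negative value.
\end{enumerate}
\end{lma}

\begin{proof}
(i) For large $r_0$ we have $0<\alpha\le1+Kr_0^{-2}$. Let $h$ be trace free with compact support, and let $p=n+\frac14$. By Kato's inequality,
$$\int|\nabla h|^2\ge\int\frac{-\Delta_gr^{-p}}{r^{-p}}\,|h|^2=\int\left[p(n+1-p)+p^2\alpha+O(r^{-2})\right]|h|^2 .$$
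Since $p(n+1-p)-2=\frac{12n-29}{16}$ and $p(n+1)-2-(n-1)(n+2)=\frac{n+1}{4}$, we obtain
$$\int\la Ph,h\ra\ge\int\left[\frac{12n-29}{16}(1-\alpha)+\frac{n+1}{4}\alpha-Cr_0^{-2}\right]|h|^2 .$$
This proves (i) for $n\ge3$. For $n=2$, average this inequality with \eqref{koiso}, whose right side is at least $\int[2(1-\alpha)-Cr_0^{-2}]|h|^2$.

(ii) The length $|\Pi|$ is constant, and $|\nabla\Pi|^2=(n+2)fr^{-2}|\Pi|^2$. For $h=r^{-n-2}\Pi\in H^1$, the integral $\int\la Ph,h\ra$ is therefore a positive multiple of
\begin{align*}
&\int_{r_0}^\infty\left[(n+2)(n+3)\frac f{r^2}-2-(n-1)(n+2)\alpha\right]r^{-n-4}\,dr\\
&\qquad=r_0^{-n-5}\left(\frac{n+1}{n+3}\,r_0^2-\frac{n-1}{n+5}\right).
\end{align*}
This is negative for small $r_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-index}]
Fix $N$ and regard $s=r_0$ as a parameter. It ranges over $(0,\infty)$ if $K\ge0$, and over $(r_c,\infty)$ if $K=-1$. Use polar coordinates $(\varrho,\vartheta)$ on $\R^2$, with $r=sy$ and $y=\sqrt{1+\varrho^2}$. Then
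$$g=\frac{s^2\,d\varrho^2}{y^2\Theta}+\frac{4\Theta\varrho^2}{f'(r_0)^2}\,d\vartheta^2+s^2y^2\sigma,\qquad \Theta=s^2+(s^2+K)\frac{1-y^{1-n}}{y^2-1}.$$
The tensor $\p_sg$ and its first two covariant derivatives are bounded on $X$, locally uniformly in $s$. Hence the min-max values $\lambda_1(s)\le\lambda_2(s)\le\cdots$ of $P$ are continuous in $s$. The Weyl tensor tends to zero at infinity, so by \eqref{koiso} the essential spectrum of $P$ lies in $[n,\infty)$. Thus any $\lambda_j(s)<n$ is an eigenvalue.

By Lemma \ref{lma-ends}(i), $\lambda_1(s)>0$ for large $s$. By Theorem \ref{thm-kernel}, no $\lambda_j(s)$ can vanish unless $K=1$ and $s=r_c$. This proves (i).

Let $K=1$. By continuity $\lambda_1(r_c)\ge0$. The kernel at $r_c$ has dimension at most one, so $\lambda_2(r_c)>0$, and hence $\lambda_2(s)>0$ for all $s$. By Lemma \ref{lma-ends}(ii), $\lambda_1(s)<0$ for small $s$. It follows that $\lambda_1<0$ on $(0,r_c)$ and $\lambda_1(r_c)=0$. This proves (ii) and (iii).
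\end{proof}

\section{Further consequences}\label{sec-other}

In \cite{IK03,KI04}, stability is formulated as the positivity of a Schr\"odinger operator. To pass to that formulation, put $\Phi=\sqrt a\,\psi$. For $\psi$ with compact support,
$$Q(\psi)=\int\left(|\p_{r_*}\Phi|^2+V_S|\Phi|^2\right)dr_*,$$
where
$$\frac{r^2V_S}{f}=\frac{\mu U}{n}+rf'\left(1-\frac U2\right)+f\left[\frac{n(n-2)}4-\frac{2(n-1)^2m(H-m)}{H^2}\right].$$
Multiplying out by $16H^2$ shows that $V_S$ is the scalar potential of \cite{KI03}. Lemma \ref{lma-key} therefore gives

\begin{cor}
Let $n\ge2$, $\ep=\pm1$, and let $N$ be admissible. For every generic $Y$, the Kodama--Ishibashi operator $-\p_{r_*}^2+V_S$ is positive on $C_c^\infty(I)$.
\end{cor}

We end by showing that the bound $\mu\ge2(n-1)K$ cannot be weakened.

\begin{prop}
Let $\ep=-1$, $K=1$ and $n<\mu<2(n-1)$. If $M$ is sufficiently close to its extremal value, then there is a family \eqref{family} with $\frac d{ds}R(\gamma_s)=0$ at $s=0$ and $\cF(\gamma_s)>0$ for small $s\neq0$.
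\end{prop}

\begin{proof}
As $M$ increases to its extremal value, $r_0$ and $r_1$ converge to a double zero of $f$. By \eqref{ids}, $H\to\mu$ uniformly on $I$, and so
$$HU\to2(n-1)m-(n-2)\mu=\nu<0 .$$
Fix $M$ such that $q<0$ on $\bar I$. Since $f$ vanishes linearly at both ends of $I$, logarithmic cut-off functions give $\psi_j\in C_c^\infty(I)$ with $0\le\psi_j\le1$, $\psi_j\to1$ pointwise and $\int af|\psi_j'|^2\to0$. Then $Q(\psi_j)<0$ for large $j$. Take $\Psi=\psi_j$, define $\chi$ by \eqref{constraint}, and recover $\phi$ and $b$ from $\Psi$ and $\chi$. The conclusion follows from \eqref{main-formula}.
\end{proof}

\end{document}
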